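# The Lieb–Thirring conjecture holds in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in all sufficiently large dimensions, the best constant in the Lieb–Thirring kinetic energy inequality is the semiclassical one. The inequality holds even with an additional positive gradient term. In these dimensions the Lieb–Thirring constant $L_{\gamma,d}$ is therefore semiclassical if and only if $\gamma\ge1$.

## 1. Introduction

Let $L_{\gamma,d}$ be the best constant in
$$\operatorname{Tr}(-\Delta-V)_-^\gamma\le L_{\gamma,d}\int_{\mathbb R^d}V_+^{\gamma+d/2}.$$
Weyl's law gives
$$L_{\gamma,d}\ge L^{\rm cl}_{\gamma,d}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}.$$
Lieb and Thirring [LT] conjectured that $L_{1,d}=L^{\rm cl}_{1,d}$ for $d\ge3$. By duality, this says that orthonormal functions with density $\rho$ have kinetic energy at least $K^{\rm cl}_d\int\rho^{1+2/d}$, where
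$$K_d^{\rm cl}\rho^{1+2/d}=\max_{v\ge0}\big(v\rho-L^{\rm cl}_{1,d}v^{1+d/2}\big).\tag{1.1}$$
The maximum is attained when $\rho=L^{\rm cl}_{0,d}v^{d/2}$.

**Previous results.**

- $L_{\gamma,d}=L^{\rm cl}_{\gamma,d}$ for $\gamma\ge3/2$. This is due to Lieb–Thirring and Aizenman–Lieb [LT, AL] for $d=1$, and to Laptev–Weidl [LW] for all $d$.
- $L_{\gamma,d}>L^{\rm cl}_{\gamma,d}$ for $\gamma<1$ and all $d$, by Helffer–Robert [HR].
- For $\gamma=1$ the best bound is $L_{1,d}\le\frac2{\sqrt3}L^{\rm cl}_{1,d}$, by Read–Schulz [RS], improving on [FHJN, CR]. It is sharp for $d=1$. The remaining one-dimensional cases were settled in [OAI].
- Nam [N] and Seiringer–Solovej [SS] proved the kinetic inequality with constant $(1-\varepsilon)K^{\rm cl}_d$ and a negative gradient term.

The value of $L_{\gamma,d}$ has remained unknown for $d\ge2$ and $\gamma<3/2$; see [B].

**Theorem 1.** *There are absolute constants $d_0$ and $c_0>0$ with the following property. If $d\ge d_0$, the functions $u_1,\dots,u_J\in H^1(\mathbb R^d)$ are orthonormal in $L^2$, and $\rho=\sum|u_j|^2$, then*
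$$\sum_j\int|\nabla u_j|^2\ \ge\ K^{\rm cl}_d\int\rho^{1+2/d}+c_0\int|\nabla\sqrt\rho|^2 .$$

**Corollary 2.** *For $d\ge d_0$, one has $L_{\gamma,d}=L^{\rm cl}_{\gamma,d}$ if and only if $\gamma\ge1$.*

For $\gamma=1$, apply Theorem 1 to the eigenfunctions and use (1.1). The other exponents follow from [AL] and [HR].

The number $d_0$ is effective but very large, and we do not compute it. The dimensions $3\le d<d_0$ remain open.

**Method.** The starting point is the mechanism that Frank and Larson [FL1, FL2] use in spectral shape optimization. In a partially semiclassical limit, each direction that becomes classical raises the Riesz exponent of the remaining quantum problem by $1/2$. Above the critical exponent, the semiclassical inequality improves by a term of the order of the second Weyl term, and this gain can absorb errors.

We make a fixed number $m$ of directions classical, using operator-valued potentials as in [LW]. The Fisher information $I(\rho)=\int|\nabla\sqrt\rho|^2$ plays the role of the perimeter. Making $m$ directions classical costs a multiple of the Fisher information in those directions. The other $d-m$ directions return a multiple of theirs. Both multiples are independent of $d$, so after averaging over directions the gain wins for large $d$.

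**Conventions.** Throughout,
$$m=100,\qquad \beta=1+m/2=51,\qquad L=L^{\rm cl}_{1,m},\qquad\langle z\rangle=1+|z|.$$
Constants $C$, and those implicit in $\lesssim$ and $\simeq$, are absolute. In particular they depend neither on $d$ nor on the size of any matrix.

If $A,A'$ have eigenpairs $(\lambda_i,e_i)$ and $(\lambda_k',e_k')$, then
$$\operatorname{tr}f(A)g(A')=\sum_{i,k} f(\lambda_i)g(\lambda_k')|\langle e_i,e_k'\rangle|^2.$$
So scalar inequalities between sums of products $f(\lambda)g(\lambda')$ pass to traces (*Klein's principle*). For example,
$$\|f(A')-f(A)\|_{HS}\le\|f'\|_\infty\|A'-A\|_{HS},$$
$$\big|\operatorname{tr}[f(A')-f(A)-f'(A)(A'-A)]\big|\le\tfrac12\|f''\|_\infty\|A'-A\|_{HS}^2.\tag{1.2}$$

## 2. A matrix inequality with the exact semiclassical term

In Sections 2 and 3 we work in $L^2(\mathbb R^m;\mathbb C^N)$. Put $P=-i\nabla$. A function $a(\xi)$ is identified with the operator $a(P)$, whose convolution kernel is $\check a$. A *state* is a finite-rank operator $0\le\Gamma\le1$ with range in $H^1$.

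For a matrix function $B$ set
$$\|B\|^2=\int\|B(x)\|_{HS}^2\,dx,\qquad\delta_zB=B(\cdot+z)-B,\qquad[B]_r=\sup_{|z|\le1/r}\|\delta_zB\|.$$
Then $\|\delta_zB\|\le\langle rz\rangle[B]_r$. For $W\ge0$ define
$$g_j=2^{j(m-2)/2}\,[(W-4^j)_+]_{2^j},\qquad\mathcal G(W)=\sum_{j\in\mathbb Z}g_j^2 .$$

**Theorem 3.** *For every matrix function $0\le W\in L^1\cap L^\infty$ and every state $\Gamma$,*
$$\operatorname{Tr}(P^2-W)\Gamma\ge-L\int\operatorname{tr}W^\beta\,dx-C\,\mathcal G(W).$$

We first treat particles moving in a single direction. Let $a\in C_c^\infty$. Call a Hermitian matrix function $B$ *admissible* for $a$ if $B-\lambda_0\in L^1\cap L^\infty$ for some scalar $\lambda_0\le\inf_{\operatorname{supp}a}|\xi|^2$. Put
$$X_\Gamma(a,B)=\operatorname{Tr}(P^2-B)a\Gamma a^*+\int\operatorname{tr}\varphi_a(B)\,dx,\qquad\varphi_a(\lambda)=\int|a|^2(\lambda-|\xi|^2)_+\frac{d\xi}{(2\pi)^m}.$$
A bounded operator $U$ commuting with $x_1$ is a direct integral of operators $U(x_1)$. We write $\|U\|_*^2=\int\|U(x_1)\|_{HS}^2\,dx_1$.

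**Lemma 4.** *Let $0<r\le1$. For $i=1,2$, let $a_i\in C_c^\infty$ be supported in $\{\xi_1\ge r,\ |\xi|\le3\}$, and let $B_i$ be admissible for $a_i$. Put $\mathbf a u=(a_1u,a_2u)$. Let $U$ be bounded and self-adjoint on $L^2(\mathbb R^m;\mathbb C^{2N})$ and commute with $x_1$. Then for any states $\Gamma_\pm$,*
$$\operatorname{Tr}U\mathbf a(\Gamma_+-\Gamma_-)\mathbf a^*\le\sum_{i,\pm}X_{\Gamma_\pm}(a_i,B_i)+Cr^{-10}\mathcal N,$$
*where $\mathcal N=\sum_i\big(\|a_i\|_{H^8}^2[B_i]_1^2+\|a_i\|_{C^8}^2\|U\|_*^2\big)$.*

*Proof.* **Step 1: freezing the potential.** Choose a smooth $\theta$ with $\theta(s)=s^2$ on $[r,3]$, with $r\le\theta'\le8$ on $\mathbb R$, and with $|\theta^{(k)}|\lesssim r^{2-k}$ for $2\le k\le8$. Put
$$\tau(\xi)=\theta(\xi_1)+\xi_2^2+\dots+\xi_m^2,\qquad B=B_1\oplus B_2,\qquad H^\pm=\tau(P)-B\mp U.$$
We have $\tau=|\xi|^2$ on the supports of the $a_i$, and $0\le\Gamma_\pm\le1$. So it suffices to prove
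$$\sum_\pm\operatorname{Tr}\mathbf a^*(H^\pm)_-\mathbf a\le2\sum_i\int\operatorname{tr}\varphi_{a_i}(B_i)+Cr^{-10}\mathcal N.\tag{2.1}$$

Regard $\check{\mathbf a}$ as a map $\mathbb C^N\to L^2(\mathbb R^m_z;\mathbb C^{2N})$, and use the Hilbert–Schmidt inner product for such maps. Then
$$\operatorname{Tr}\mathbf a^*(H^\pm)_-\mathbf a=\int\langle\check{\mathbf a},(H_x-E_x^\pm)_-\check{\mathbf a}\rangle\,dx,$$
where
$$H_x=\tau(P)-B(x),\qquad E_x^\pm=B(x+z)-B(x)\pm U_x,\qquad U_x=e^{ixP}Ue^{-ixP}.$$

We use $\lambda_-=-\frac\lambda2+\frac1\pi\int_0^\infty(1+t\operatorname{Im}(\lambda+it)^{-1})\,dt$ and the resolvent identity. With $E=E_x^\pm$, the integrand becomes
$$\sum_i\operatorname{tr}\varphi_{a_i}(B_i(x))+\tfrac12\langle\check{\mathbf a},E\check{\mathbf a}\rangle+\frac1\pi\int_0^\infty t\operatorname{Im}\big(\langle v',Ev\rangle+J\big)dt.\tag{2.2}$$
Here
$$v=(H_x+it)^{-1}\check{\mathbf a},\quad v'=(H_x-it)^{-1}\check{\mathbf a},\quad J=\langle Ev',GEv\rangle,\quad G=(H_x-E+it)^{-1}.$$

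**Step 2: complex translation in $\xi_1$.** This is a version of the method of [JMP]. For a function $g(\xi)$ put
$$g_\eta=\sum_{k=0}^6\frac{(i\eta)^k}{k!}\partial_1^kg,\qquad\mathcal D=\partial_\eta-i\partial_1.$$
Then $\mathcal Dg_\eta=-i(i\eta)^6\partial_1^7g/6!$. For $0\le\eta\le\eta_0=cr$, with $c$ small,
$$\operatorname{Im}\tau_\eta\ge r\eta/2,\qquad|\mathcal D\tau_\eta|\lesssim r^{-5}\eta^6.$$
Moreover $\mathcal D\tau_\eta=0$ on $\operatorname{supp}a_i$. Define
$$f_i(\xi,\lambda)=\frac{(a_i)_\eta}{\tau_\eta-\lambda+it},\qquad\overline{f_i'(\xi,\lambda)}=\frac{(\bar a_i)_\eta}{\tau_\eta-\lambda+it}.$$
Extend $v,v',G,J$ to $\eta>0$ by setting $v_i(z)=\check f_i(z,B_i(x))$ and $v_i'(z)=\check f_i'(z,B_i(x))$, and replacing $\tau$ by $\tau_\eta$ in $G$. With $\varepsilon=t+r\eta/2$ we have $\|G\|\le1/\varepsilon$. Put also $\Psi_i(z,\lambda)=\overline{\check f_i'}\,\check f_i$.

Translating all symbols by a real $s$ in $\xi_1$ multiplies $v,v'$ by $e^{-isz_1}$ and conjugates $G$ by the same factor. This factor commutes with $E$, so $J$ and $\Psi_i$ do not change. Hence $\partial_\eta J$ and $\partial_\eta\Psi_i$ are given by the Leibniz rule with $\mathcal D$ in place of $\partial_\eta$. In each resulting term, either one numerator is replaced by its image under $\mathcal D$, or $G$ is replaced by $-G(\mathcal D\tau_\eta)G$.

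Consider $f=\alpha(\xi)(\tau_\eta-\lambda+it)^{-k}$, where $k\in\{1,2\}$ and $\operatorname{supp}\alpha\subset\operatorname{supp}a_i$. Plancherel's theorem and the inequality
$$\sup_\lambda|F|^2\le\int(\varepsilon^{-1}|F|^2+\varepsilon|\partial_\lambda F|^2)\,d\lambda\tag{2.3}$$
give
$$\int\langle z\rangle^2\sup_\lambda|\check f(z,\lambda)|^2dz\lesssim\varepsilon^{-2k}(1+\varepsilon^{-1})^2\|\alpha\|_{H^1}^2.\tag{2.4}$$
For $k=1$, apply (2.3) to $F(\lambda)=U_x\check f(\cdot,\lambda)e$, and sum over an eigenbasis $e$ of $B_i(x)$. The sum on the right does not depend on the basis, so
$$\int\|U_x\check f(\cdot,B_i(x))\|_{HS}^2\,dx\lesssim\varepsilon^{-2}\|U\alpha(P)\|_{HS}^2\lesssim\varepsilon^{-2}\|\alpha\|_\infty^2\|U\|_*^2.\tag{2.5}$$
The same bounds hold for $\bar f$. Finally, since $\eta\le2\varepsilon/r$, for $k=2,3$ we have
$$\varepsilon^{-k}(1+\varepsilon^{-1})^2\Big|_{\eta=\eta_0}+\int_0^{\eta_0}r^{-5}\eta^6\varepsilon^{-k}(1+\varepsilon^{-1})^3d\eta\lesssim r^{-10}(1+t)^{-k}.\tag{2.6}$$

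**Step 3: the quadratic term.** By (2.4), (2.5) and Cauchy–Schwarz,
$$\int|J|\,dx\lesssim\varepsilon^{-3}(1+\varepsilon^{-1})^2\mathcal N,\qquad\int|\partial_\eta J|\,dx\lesssim r^{-5}\eta^6\varepsilon^{-3}(1+\varepsilon^{-1})^3\mathcal N.$$
By (2.6), at $\eta=0$ we get $\int|J|\,dx\lesssim r^{-10}(1+t)^{-3}\mathcal N$. This is integrable against $t\,dt$.

**Step 4: the linear terms.** The contributions of $U$ to $\langle\check{\mathbf a},E\check{\mathbf a}\rangle$ and $\langle v',Ev\rangle$ cancel in the sum over $\pm$. The rest of $\langle\check{\mathbf a},E\check{\mathbf a}\rangle$ has zero integral in $x$. The rest of $\langle v',Ev\rangle$ is
$$\Lambda(x,t)=\sum_i\int\operatorname{tr}\big[\Psi_i(z,B_i(x))\,\delta_zB_i(x)\big]dz.$$
By (2.4) and (2.6), at $\eta=0$ and for $j=0,1$,
$$\int\langle z\rangle^2\sup_\lambda|\partial_\lambda^j\Psi_i|\,dz\lesssim r^{-10}(1+t)^{-2-j}\|a_i\|_{H^8}^2.\tag{2.7}$$
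Apply (1.2) to a primitive $F$ of $\Psi_i(z,\cdot)$. Since $\int\operatorname{tr}\delta_zF(B_i)\,dx=0$, we obtain
$$\Big|\int\Lambda(x,t)\,dx\Big|\lesssim r^{-10}(1+t)^{-3}\mathcal N.$$

The $x$ and $t$ integrals may be interchanged. Indeed, $\int|\Lambda|\,dx$ is bounded in $t$ by (2.7) with $j=0$. Also $\int|\operatorname{Im}\Lambda|\,dx=O(t^{-3})$ as $t\to\infty$, because the leading term $-t^{-2}|\check a_i|^2$ of $\Psi_i$ is real. This proves (2.1). ∎

By rotation, Lemma 4 holds with any direction in place of $e_1$.

## 3. Proof of Theorem 3

Fix $\Gamma$, write $X=X_\Gamma$, and assume $\mathcal G(W)<\infty$.

Choose finitely many real $C_c^\infty$ functions, each supported in a ball of radius $1/4$ centred in $\{1\le|\xi|\le2\}$, whose dyadic dilates satisfy $\sum a^2=1$ on $\mathbb R^m\setminus\{0\}$. We call the dilates by $2^j$ the *windows of level $j$*. Dyadic rescaling shifts the levels and multiplies $X$ and $g_j^2$ by the same factor. So each estimate need only be proved at level $0$.

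Let $a'$ be supported in one of the level-0 balls, and let $B$ be admissible for it. Lemma 4 with $U=0$ and $a_2=0$ gives
$$X(a',B)\ge-C_1\|a'\|_{H^8}^2[B]_1^2.\tag{3.1}$$

Let $\kappa$ equal $1$ on $[0,\frac1{16}]$, vanish on $[\frac18,\infty)$, and be linear in between. Put
$$B_j=\max(W,4^{j-1}),\qquad\kappa_j=\kappa(4^{-j}W).$$
Both are Lipschitz functions of $(W-4^{j-3})_+$, and $B_j-W\ge\frac184^j\kappa_j^2$. For a window $a$ of level $j$,
$$X(a,W)=X(a,B_j)+\operatorname{Tr}(B_j-W)a\Gamma a.$$
By (3.1), we can fix $C_2$ so that $Y_a:=X(a,W)+C_2g_{j-3}^2$ satisfies
$$Y_a\ge g_{j-3}^2+\tfrac184^j\|\kappa_ja\Gamma^{1/2}\|_{HS}^2,\qquad Y_a\ge X(a,B_j).\tag{3.2}$$

Let $\mathcal R=W-\sum_aaWa$ be the localization error. Then $\sum Y_a<\infty$ and
$$\operatorname{Tr}(P^2-W)\Gamma+L\int\operatorname{tr}W^\beta=\sum_aY_a-C\mathcal G(W)-\operatorname{Tr}\mathcal R\Gamma.\tag{3.3}$$
We will control $\operatorname{Tr}\mathcal R\Gamma$ by the excess energies $Y_a$. For a constant potential, control of the density by the excess energy is the subject of [FLLS].

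**Lemma 5.** *Let $a$ be a window of level $j$. Let $c(\xi)=\int e^{iz\cdot\xi}d\mu(z)$, where the complex measure $\mu$ has all moments finite. Then*
$$X(ca,B_j)+4^j\|\kappa_jca\Gamma^{1/2}\|_{HS}^2\lesssim\Big(\int\langle2^jz\rangle^8d|\mu|\Big)^2Y_a.$$

*Proof.* Take $j=0$ and $E=\delta_{-z}B_0$. Then $X(e^{iz\cdot\xi}a,B_0)=X(a,B_0+E)$. Since $\varphi_a''$ is bounded, (1.2) gives
$$X(a,B_0+E)+X(a,B_0-E)\le2X(a,B_0)+C\|E\|^2.$$
Bounding the second term from below by (3.1), we get $X(e^{iz\cdot\xi}a,B_0)\lesssim\langle z\rangle^2Y_a$.

The quadratic form $\mathfrak q(a')=X(a',B_0)+C_1\|a'\|_{H^8}^2[B_0]_1^2$ is nonnegative by (3.1). It therefore satisfies $0\le\mathfrak q(e^{iz\cdot\xi}a)\lesssim\langle z\rangle^{16}Y_a$. Also
$$\|\kappa_0e^{izP}a\Gamma^{1/2}\|_{HS}\le\|\kappa_0a\Gamma^{1/2}\|_{HS}+C\|\delta_{-z}\kappa_0\|\lesssim\langle z\rangle Y_a^{1/2}.$$
Now apply Minkowski's inequality to both quadratic forms. ∎

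Define $\operatorname{Op}(A)$ by
$$\widehat{\operatorname{Op}(A)\psi}(p)=(2\pi)^{-m}\int A(p-q,q)\hat\psi(q)\,dq.$$
Thus the symbol $A(k,q)=\hat u(k)$ gives multiplication by $u$.

**Lemma 6.** *Let $a,b$ be windows of levels $0$ and $l\le0$. Put $\sigma=2^l$ and $Y=Y_a+Y_b$. Let $\mu(k,q)$ be smooth in $q$ and supported in $\{|q|\le3\sigma,\ |q+k|\le3\}$, with $|\partial_q^\alpha\mu|\lesssim\sigma^{-|\alpha|}|k|$ for $|\alpha|\le17$. Then for every matrix function $u\in L^2$,*
$$|\operatorname{Tr}a\operatorname{Op}(\hat u\mu)\,b\,\Gamma|\lesssim\sigma\|u\|\,Y^{1/2}.$$

*Proof.* For $|y|\le1$ put $Q_y=e^{iyP}\Gamma e^{-iyP}-\Gamma$.

**Step 1: momenta in a common half-space.** Fix $r\le\sigma$ and a direction, which we call $e_1$. Choose $c\in C_c^\infty((r,4))$ with $c=1$ on $[2r,3]$ and $|c^{(k)}|\lesssim r^{-k}$ for $k\le10$. Then $\int\langle z\rangle^8|\check c(z)|\,dz\lesssim r^{-10}$.

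Apply Lemma 4 with
$$a_1=c(\xi_1)a,\qquad a_2=e^{is\xi_1}c(\xi_1)b,\qquad U=\begin{pmatrix}0&T\\T^*&0\end{pmatrix},$$
with the potentials $B_0,B_l$ and the states $e^{iyP}\Gamma e^{-iyP},\Gamma$. By Lemma 5, the $X$ terms are at most $Cr^{-20}\langle s\rangle^{16}Y$. We also have
$$\|a_2\|_{H^8}^2\lesssim\sigma^mr^{-16}\langle s\rangle^{16},\qquad[B_l]_1^2\lesssim\sigma^{2-m}Y_b,$$
so $\mathcal N\lesssim r^{-16}\langle s\rangle^{16}(Y+\|T\|_*^2)$. Multiplying $T$ by a complex number and optimizing gives
$$|\operatorname{Tr}a_1Ta_2Q_y|\lesssim r^{-26}\langle s\rangle^{16}\|T\|_*Y^{1/2}\tag{3.4}$$
for every bounded $T$ commuting with $x_1$.

Suppose $A(k,q)$ is supported where both $q$ and $q+k$ lie in $\{\xi_1\ge2r,\ |\xi|\le3\}$. Fourier expansion in $q_1$ gives
$$\operatorname{Op}(A)=\int c(P_1)T_se^{isP_1}c(P_1)\,ds,$$
where the symbol of $T_s$ does not depend on $q_1$. So $T_s$ commutes with $x_1$. It is bounded when $\|T_s\|_*<\infty$, because $k$ ranges over a bounded set. By (3.4), Cauchy–Schwarz and Plancherel,
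$$|\operatorname{Tr}a\operatorname{Op}(A)bQ_y|\lesssim r^{-26}Y^{1/2}\sum_{|\alpha|\le17}\|\partial_q^\alpha A\|_{L^2}.\tag{3.5}$$

**Step 2: general momenta.** Let $A$ be supported like $\mu$, with $\|\partial_q^\alpha A\|_{HS}\lesssim\sigma^{-|\alpha|}\|\hat u(k)\|_{HS}$. Let $q^\perp$ be the component of $q$ orthogonal to $k$.

Choose $\zeta\in C_c^\infty((8,32))$ with $\sum_{r\in2^{\mathbb Z}}\zeta(\cdot/r)=1$ on $(0,\infty)$. Choose a smooth $\chi\ge0$ that vanishes on $(-\infty,3]$ and equals $1$ on $[4,\infty)$. For $e\in S^{m-1}$ put
$$\omega_{r,e}=\mathbf 1\{|e\cdot k|\le r|k|/3\}\,\chi(q^\perp\cdot e/r),\qquad A_{r,e}=A\,\zeta(|q^\perp|/r)\,\frac{\omega_{r,e}}{\int\omega_{r,e'}\,de'}.$$
Then $A=\sum_{r\le\sigma}\int A_{r,e}\,de$ in $L^2$.

On the support of $A_{r,e}$, both $q\cdot e$ and $(q+k)\cdot e$ differ from $q^\perp\cdot e$ by at most $r$. Hence both are at least $2r$, and (3.5) applies in the direction $e$.

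For $|q^\perp|\ge8r$ the denominator is $\gtrsim r$, and its $q$-derivatives are $O(r^{1-|\alpha|})$. For fixed $k$, the $q$-support of $A_{r,e}$ has measure $O(r^{m-1})$. Therefore
$$\|\partial_q^\alpha A_{r,e}\|_{L^2}\lesssim r^{(m-1)/2-1-|\alpha|}\|u\|.$$
Since $m=100$, we conclude that
$$|\operatorname{Tr}a\operatorname{Op}(A)bQ_y|\lesssim\sum_{r\le\sigma}r^{(m-1)/2-44}\|u\|Y^{1/2}\lesssim\sigma\|u\|Y^{1/2}.$$

**Step 3: from $Q_y$ to $\Gamma$.** Let $\Omega(k)$ be the mean of $|e^{iy\cdot k}-1|^2$ over $|y|\le1$. Then $\Omega\simeq|k|^2$ for $|k|\le6$. Moreover
$$\operatorname{Tr}a\operatorname{Op}(A)bQ_y=\operatorname{Tr}a\operatorname{Op}\big((e^{-iy\cdot k}-1)A\big)b\Gamma.$$
Apply Step 2 to $A=\hat u\mu\,(e^{iy\cdot k}-1)/\Omega$ and average over $y$. ∎

**End of the proof of Theorem 3.** Let $a,b$ be windows of levels $j\ge l$, let $Y=Y_a+Y_b$, and let $M\ge3$ be an integer. We claim that
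$$|\operatorname{Tr}a^2\mathcal Rb^2\Gamma|\le2^{l-j}\Big(C4^{-M}Y+C_M(g_{l-M}+g_{j-3})Y^{1/2}\Big),\tag{3.6}$$
with $C$ independent of $M$.

Take $j=0$ and $\sigma=2^l$. Then $a\mathcal Rb=\operatorname{Op}(\hat W(k)\mu_0(q+k,q))$, where
$$\mu_0(p,q)=\tfrac12a(p)b(q)\sum_{\text{windows }c}(c(p)-c(q))^2.$$
In this formula split $W=W'+W''$, where $W'=\min(W,(2\epsilon-W)_+)$ and $\epsilon=4^{l-M}$.

*The part $W'$.* We have $W'=\kappa_0W'\kappa_l$ and $0\le W'\le\epsilon$. Also $\mu_0=\int e^{-iz\cdot p+iz'\cdot q}d\mu(z,z')$ with $\int\langle z\rangle^8\langle\sigma z'\rangle^8d|\mu|\lesssim1$. By Lemma 5, this part contributes at most
$$\epsilon\int\|\kappa_0e^{izP}a\Gamma^{1/2}\|_{HS}\|\kappa_le^{iz'P}b\Gamma^{1/2}\|_{HS}\,d|\mu|\lesssim\epsilon\sigma^{-1}Y=4^{-M}\sigma Y.$$

*The part $W''$.* This is a 2-Lipschitz function of $(W-\epsilon)_+$, so
$$[W'']_1\le C_M\sigma^{1-m/2}g_{l-M}.\tag{3.7}$$

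If $l\ge-3$, apply Lemma 6 with $\mu=\mu_0(q+k,q)/|k|$ and $\hat u=|k|\mathbf 1_{|k|\le6}\hat W''$. Since $\|u\|\lesssim[W'']_1$, this gives (3.6).

If $l\le-4$, no window meets both supports, so $\mu_0=a(p)b(q)$. The contribution is then $\int\operatorname{tr}\varsigma W''$, where $\varsigma(x)=(b^2\Gamma a^2)(x,x)$. The Fourier transform of $\varsigma$ is supported in $|k|>1/2$. We use three bounds:
$$\|\varsigma\|\lesssim\sigma Y^{1/2},\qquad\|\varsigma\kappa_0\|\lesssim\sigma^{m/2}Y^{1/2},\qquad\|(1-\kappa_0)\delta_zW''\|\lesssim\langle z\rangle g_{-3}.$$

- The first follows from Lemma 6 by duality.
- For the second, the map $\psi\mapsto(b^2\Gamma^{1/2}\psi)(x)$ has norm $O(\sigma^{m/2})$, and $\|\kappa_0a^2\Gamma^{1/2}\|_{HS}^2\lesssim Y$ by Lemma 5.
- The third follows from Klein's principle. For $\lambda\ge\frac1{16}$ and $\lambda'\ge0$ we have $|\lambda-\lambda'|\le\frac43|(\lambda-\frac1{64})_+-(\lambda'-\frac1{64})_+|$.

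Take a Schwartz function $\phi$ with $\int\phi=1$ and $\hat\phi$ supported in $|k|<1/2$. Then
$$\int\operatorname{tr}\varsigma W''=-\int\phi(z)\int\operatorname{tr}\big[\varsigma\kappa_0\,\delta_zW''+\varsigma(1-\kappa_0)\delta_zW''\big]dx\,dz.$$
The three bounds and (3.7) now give (3.6).

Interchanging $a$ and $b$ conjugates the trace in (3.6). Summing over all pairs therefore gives
$$|\operatorname{Tr}\mathcal R\Gamma|\le C4^{-M}\sum Y_a+C_M\,\mathcal G(W)^{1/2}\Big(\sum Y_a\Big)^{1/2}.$$
Fix $M$ large. The right side is then at most $\sum Y_a+C\mathcal G(W)$, and (3.3) proves Theorem 3. ∎

## 4. A dimension-free gain for large exponents

The next lemma is a quantitative form of Stubbe's monotonicity argument [St].

**Lemma 7.** *Let $s\ge3$. Let $\varrho\ge0$ be a finite-rank operator on $L^2(\mathbb R^n)$ with range in $H^1$, whose density $\nu$ has a finite second moment. Then for every $0\le v\in L^{s+n/2}$,*
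$$\operatorname{tr}(-\Delta\varrho)+(s-1)\operatorname{tr}(\varrho/s)^{\frac s{s-1}}\ge\int\big(v\nu-L^{\rm cl}_{s,n}v^{s+n/2}\big)+\tfrac16I(\nu).$$

*Proof.* By density and Sobolev's inequality we may take $v\in C_c^\infty$. For a real $C_c^\infty$ vector field $F$ put $Q=-\operatorname{div}F-|F|^2$. Completing the square shows that $I(\nu)=\sup_F\int Q\nu$.

For $t\ge0$ and $\epsilon>0$ let
$$H=-\hbar^2\Delta-\hbar^2Q/6-v+\epsilon|y|^2+t.$$
Denote its eigenvalues by $-\lambda_i$ and its eigenfunctions by $\psi_i$. Put $\phi(\lambda)=\lambda_+^3$ and $\Phi(\hbar)=\hbar^n\sum\phi(\lambda_i)$.

The commutator identities $[H,y]=-2\hbar^2\nabla$ and $\sum_\alpha[y_\alpha,[H,y_\alpha]]=2n\hbar^2$ give the sum rule
$$n\sum_i\phi(\lambda_i)=2\hbar^2\sum_{i,k}|\langle\psi_i,\nabla\psi_k\rangle|^2\,\frac{\phi(\lambda_i)-\phi(\lambda_k)}{\lambda_i-\lambda_k},$$
in which the terms with $\lambda_i=\lambda_k$ vanish. A direct computation shows that
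$$\frac{\phi'(\lambda)+\phi'(\lambda')}2-\frac{\phi(\lambda)-\phi(\lambda')}{\lambda-\lambda'}\ge\tfrac12(\lambda_+-\lambda_+')^2.$$
Let $\nu_\hbar(y)=3\int|H_-(y,y')|^2dy'$ be the density of $3H_-^2$. The Feynman–Hellmann formula now gives
$$\hbar^{1-n}\Phi'=n\sum\phi(\lambda_i)-2\hbar^2\sum\phi'(\lambda_i)\|\nabla\psi_i\|^2+\frac{\hbar^2}3\int Q\nu_\hbar\le\hbar^2\Big(\tfrac13I(\nu_\hbar)-\|[\nabla,H_-]\|_{HS}^2\Big).$$

The kernel of $[\nabla,H_-]$ is $(\nabla_y+\nabla_{y'})H_-(y,y')$, and
$$\nabla\nu_\hbar=6\operatorname{Re}\int\overline{H_-}\,(\nabla_y+\nabla_{y'})H_-\,dy'.$$
By Cauchy–Schwarz, $I(\nu_\hbar)\le3\|[\nabla,H_-]\|_{HS}^2$. Hence $\Phi'\le0$.

Weyl's law as $\hbar\to0$ gives $\Phi(1)\le L^{\rm cl}_{3,n}\int(v-t)_+^{3+n/2}$. Take $t=0$ if $s=3$, and integrate against $t^{s-4}dt$ if $s>3$. In both cases
$$\operatorname{tr}(-\Delta-Q/6-v+\epsilon|y|^2)_-^s\le L^{\rm cl}_{s,n}\int v^{s+n/2}.$$
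Finally use Young's inequality $\operatorname{tr}A\varrho\le\operatorname{tr}A^s+(s-1)\operatorname{tr}(\varrho/s)^{s/(s-1)}$, with $A$ the negative part on the left. Let $\epsilon\to0$ and take the supremum over $F$. ∎

## 5. Splitting the variables

From now on $d=m+n\ge3m^2$, and points of $\mathbb R^d$ are written $(x,y)\in\mathbb R^m\times\mathbb R^n$.

It suffices to prove Theorem 1 for finite families of Schwartz functions with $\sum|u_j\rangle\langle u_j|\le1$ and $\rho>0$ everywhere. Indeed, approximate the given family in $H^1$ by orthonormal Schwartz functions, multiply these by $\sqrt{1-\epsilon}$, and adjoin $\sqrt\epsilon$ times a normalized Gaussian. The inequality passes to the limit by lower semicontinuity.

Put
$$T_x=\sum_j\int|\nabla_xu_j|^2,\qquad I_x=\int|\nabla_x\sqrt\rho|^2,\qquad\mathcal E=K_d^{\rm cl}\int\rho^{1+2/d},$$
and define $T_y,I_y$ in the same way. On $L^2(\mathbb R^n)$ let
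$$\varrho(x)=\sum_j|u_j(x,\cdot)\rangle\langle u_j(x,\cdot)|,\qquad A_*=(\varrho/\beta L)^{1/(\beta-1)}.$$
For operator functions $A\ge0$ with $\int\operatorname{tr}A^\beta<\infty$, set
$$\mathcal S(A)=\int\operatorname{tr}(A\varrho-LA^\beta)\,dx.$$

Apply Lemma 7 to $\varrho(x)/L$ with $s=\beta$. Since $L\,L^{\rm cl}_{\beta,n}=L^{\rm cl}_{1,d}$, optimizing over $v$ as in (1.1) gives
$$T_y+\mathcal S(A_*)\ge\mathcal E+\tfrac16I_y.\tag{5.1}$$

**Proposition 8.** *There is an absolute constant $\vartheta\in(0,\frac12)$ such that, for every $A$ as above,*
$$T_x\ge\vartheta\,\mathcal S(A_*)+(1-\vartheta)\,\mathcal S(A)-C\mathcal G(A).$$

*Proof.* Put
$$\mathsf b(A,A')=\int\operatorname{tr}\big[A^\beta-A'^\beta-\beta A'^{\beta-1}(A-A')\big]dx.$$
For scalars $\lambda,\lambda'\ge0$ the bracket is comparable to $(\lambda+\lambda')^{\beta-2}(\lambda-\lambda')^2$. Up to a constant, this dominates $\sum_j4^{j(\beta-2)}|(\lambda-4^j)_+-(\lambda'-4^j)_+|^2$. By Klein's principle,
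$$\mathsf b(A,A')\simeq\mathsf b(A',A),\qquad\mathcal G(A')^{1/2}\le\mathcal G(A)^{1/2}+C\,\mathsf b(A',A)^{1/2}.\tag{5.2}$$

Approximate $A$, in the norm $(\int\operatorname{tr}|\cdot|^\beta)^{1/\beta}$, by bounded, compactly supported, nonnegative functions acting on finite-dimensional subspaces of $L^2(\mathbb R^n)$. Compressing the state to such a subspace does not increase $T_x$. So Theorem 3 and (5.2) give
$$T_x\ge\mathcal S(A)-C\mathcal G(A).\tag{5.3}$$

Apply (5.3) to $A_\eta=(1-\eta)A+\eta A_*$. We have $\mathcal S(A_*)-\mathcal S(A)=L\,\mathsf b(A,A_*)$. By concavity,
$$\mathcal S(A_\eta)\ge\mathcal S(A)+\eta L\,\mathsf b(A,A_*).$$
The function $\eta\mapsto\mathsf b(A_\eta,A)$ is a polynomial of degree at most $\beta$. It vanishes to second order at $0$ and is nondecreasing on $[0,1]$. By equivalence of norms on such polynomials, it is at most $C\eta^2\mathsf b(A_*,A)$. Hence (5.2) gives
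$$\mathcal G(A_\eta)\le2\mathcal G(A)+C\eta^2\,\mathsf b(A,A_*).$$
Choose $\eta$ small and put $\vartheta=\eta/2$. ∎

## 6. A comparison potential

We mollify the Thomas–Fermi potential of $\rho$ in the $x$ variables only, over $R$ local wavelengths. All constants below are independent of $R\ge1$.

**Lemma 9.** *There is a smooth $V>0$, tending to zero at infinity, such that $w:=V/d$ and $\tilde\rho:=L^{\rm cl}_{0,d}V^{d/2}$ satisfy $\tilde\rho\in L^1$ and:*

*(a) $|\nabla_xV|^2\lesssim R^{-2}w^3$;*

*(b) $\int|\nabla_x\sqrt{\tilde\rho}|^2\lesssim I_x$ and $\int|\nabla_y\sqrt{\tilde\rho}|^2\lesssim I_y$;*

*(c) $\int(V\rho-L^{\rm cl}_{1,d}V^{1+d/2})\ge\mathcal E-CR^2I_x$.*

*Proof.* Let $k$ be the probability density on $\mathbb R^m$ proportional to $(1+|x|^2)^{-(m+4)/2}$. Put $k_\ell=\ell^{-m}k(\cdot/\ell)$, and let $*$ denote convolution in $x$.

Since $|\ell\partial_\ell\log k_\ell|\le m$, the function $\log(\ell^dk_\ell*\rho)$ has derivative at least $d/2$ with respect to $\log\ell$. So there is a unique smooth $\ell=\ell(x,y)$ with
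$$(k_\ell*\rho)(x,y)=L^{\rm cl}_{0,d}(dR^2\ell^{-2})^{d/2}.$$
Put $V=dR^2\ell^{-2}$. Then $\tilde\rho=k_\ell*\rho$ and $w=R^2\ell^{-2}$.

The function $V$ is bounded because $\rho$ is. On $\{V\ge t\}$, with $t>0$, the length $\ell$ stays in a compact subset of $(0,\infty)$, so $k*\rho$ is bounded below there. Hence this set is bounded, and $V\to0$ at infinity.

Write $h=\sqrt\rho$ and $\tilde h=\sqrt{\tilde\rho}$. For each coordinate derivative $\partial$, implicit differentiation and Cauchy–Schwarz give
$$|\partial\tilde\rho|\le2|k_\ell*\partial\rho|,\qquad|\partial\tilde h|^2\le4\,k_\ell*|\partial h|^2.\tag{6.1}$$
Since $|\nabla k_\ell|\lesssim k_\ell/\ell$ and $\nabla V=2w\nabla\log\tilde\rho$, this proves (a).

Now fix $y$. Let $|x-x'|\le|z|$ and $\lambda=1+|z|/\ell(x')$. The values of $k_{\ell(x')}*\rho$ at $x$ and $x'$ differ by a factor of at most $\lambda^{m+4}$. Therefore
$$d\,\big|\log(\ell(x)/\ell(x'))\big|\le2(m+4)\log\lambda.\tag{6.2}$$
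As $d\ge2m(m+4)$, this implies
$$k_{\ell(x)}(z)\,(1+|z|/\ell(x))^2\lesssim\ell(x')^{-m}\lambda^{-m-1}.\tag{6.3}$$
The integral of the right side in $z$ is an absolute constant. Taking $x'=x+z$ and using (6.1) gives (b), and also $\tilde\rho\in L^1$.

Put $g=h-\tilde h$. Then
$$g(x)^2\le\int k_{\ell(x)}(z)|h(x+z)-h(x)|^2dz\le\int_0^1\!\!\int k_{\ell(x)}(z)|z|^2|\nabla_xh(x+sz)|^2dz\,ds.$$
Using (6.3) with $x'=x+sz$, together with (b), we get
$$\int_{\mathbb R^d}(|\nabla_xg|^2+\ell^{-2}g^2)\lesssim I_x.\tag{6.4}$$

With $u=\rho/\tilde\rho$, Taylor's formula gives
$$K_d^{\rm cl}\rho^{1+2/d}-V\rho+L^{\rm cl}_{1,d}V^{1+d/2}=2w\tilde\rho\int_1^u(u-s)s^{2/d-1}ds.$$
The integral is at most $(u-1)^2$ for $u\le4$, and at most $u^{1+2/d}\log u\lesssim u^{1+2/m}$ for $u\ge4$. So the whole expression is
$$\lesssim R^2\ell^{-2}\big(g^2+\tilde\rho^{-2/m}|g|^{2+4/m}\big).$$

The first term is controlled by (6.4). For the second, consider a ball $B=B(x_0,\ell(x_0))\subset\mathbb R^m$. By (6.2), $\ell$ and $\tilde\rho$ are comparable on $B$ to their values at $x_0$. Also $\int_Bg^2\lesssim\ell(x_0)^m\tilde\rho(x_0)$. The Gagliardo–Nirenberg inequality on $B$ therefore gives
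$$\int_B\ell^{-2}\tilde\rho^{-2/m}|g|^{2+4/m}\lesssim\int_B(|\nabla_xg|^2+\ell^{-2}g^2).$$
Sum over a Besicovitch cover of an arbitrary bounded set, integrate in $y$, and use (6.4). This proves (c). ∎

## 7. The error term

On $L^2(\mathbb R^n)$ let $Z(x)=\Delta_y+V(x,\cdot)$, and put
$$D=L^{\rm cl}_{1,d}\int V^{1+d/2}-L\int\operatorname{tr}Z_+^\beta\,dx.$$

**Lemma 10.** *We have $D\ge0$ and $\mathcal G(Z_+)\lesssim I_x+R^{-2}(D+I_y)$.*

*Proof.* For $t>0$ let $\varrho_t=3(Z-t)_+^2$, with density $\nu_t$. This operator has finite rank, and its eigenfunctions are smooth and decay exponentially. Put
$$p=2+n/2\in[d/4,d/2],\qquad c_n=(p+1)L^{\rm cl}_{3,n},\qquad\nu^0=c_nV^p.$$
Since $c_n/L^{\rm cl}_{0,d}\simeq d^{m/2-2}$, we have
$$\nu^0\simeq w^{3-\beta}\tilde\rho,\qquad|\nabla_y\sqrt{\nu^0}|^2\lesssim w^{3-\beta}|\nabla_y\sqrt{\tilde\rho}|^2.\tag{7.1}$$
Define
$$D_t(x)=L^{\rm cl}_{3,n}\int(V-t)_+^{p+1}dy-\operatorname{tr}(Z-t)_+^3.$$
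The Aizenman–Lieb identity gives, with an absolute constant $c>0$,
$$D=c\int_0^\infty t^{\beta-4}\int D_t\,dx\,dt.\tag{7.2}$$

**Step 1: reduction to densities.** Let $F=(Z(x')-4^j)_+-(Z(x)-4^j)_+$. Let $\Pi,\Pi'$ be the spectral projections of $Z(x),Z(x')$ onto $(4^j,\infty)$. Then $(1-\Pi')F(1-\Pi)=0$. Also $\|F\psi\|\le\|(Z(x')-Z(x))\psi\|$ for every eigenvector $\psi$ of either operator. Hence
$$\|F\|_{HS}^2\le\operatorname{tr}\big[(V(x',\cdot)-V(x,\cdot))^2(\Pi+\Pi')\big].$$
For $4^{j-1}\le t\le2\cdot4^{j-1}$ we have $\Pi\lesssim4^{-2j}\varrho_t(x)$. The map $x\mapsto\varrho_t(x)$ is continuous in trace norm, and $\nabla_xV$ is uniformly continuous. Subdividing the segment $[x,x+z]$ and passing to the limit gives
$$\|\delta_z(Z-4^j)_+\|^2\lesssim4^{-2j}|z|^2\int_{\mathbb R^d}|\nabla_xV|^2\nu_t.$$
Consequently
$$\mathcal G(Z_+)\lesssim\int_0^\infty t^{\beta-6}\int_{\mathbb R^d}|\nabla_xV|^2\nu_t\,dt.\tag{7.3}$$

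**Step 2: the density above a semiclassical envelope.** Put
$$\bar\nu_t=\begin{cases}2e^{-t/(8w)}\nu^0,&w\le t,\\2^8(w/t)^{21}\nu^0,&w>t.\end{cases}$$
We claim that for every $x$ and $t$,
$$\int_{\nu_t>\bar\nu_t}w^3t^{-2}\nu_t\,dy\lesssim D_t+\int_{w>t}(w/t)^{23}|\nabla_y\sqrt{\nu^0}|^2dy.\tag{7.4}$$

Fix $x,t$ and write $\nu=\nu_t$. Lemma 7 for $\varrho_t$, with $s=3$, reads
$$\int\Big[(v-V+t)\nu-L^{\rm cl}_{3,n}\big(v^{p+1}-(V-t)_+^{p+1}\big)\Big]+\tfrac16I(\nu)\le D_t.$$
Let $v\ge(V-t)_+$ be bounded, and let $E\subset\{\nu>2c_nv^p\}$. Use the potential equal to $v$ on $E$ and to $(V-t)_+$ elsewhere. By convexity,
$$\tfrac12\int_E(v-V+t)\nu+\tfrac16I(\nu)\le D_t.\tag{7.5}$$
In particular $D_t\ge0$, so $D\ge0$.

For the region $w\le t$, take $v=(V-t/2)_+$. Then $v-V+t\ge t/2$ and $c_nv^p\le e^{-t/(8w)}\nu^0$. Since $w^3t^{-2}\le t$ there, (7.5) bounds this part of (7.4) by $4D_t$.

For the region $2^jt<w\le2^{j+1}t$, with $j\ge0$, we use a Caccioppoli-type argument. On all of $\mathbb R^n$ define
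$$\bar w=\max(w,2^jt),\quad v=(d+1)\bar w,\quad\Lambda=2\cdot8^j,\quad h=\sqrt\nu,\quad h_0=(\Lambda c_nv^p)^{1/2}.$$
The set $E=\{h>h_0\}$ is bounded. Since $v-V+t\ge\bar w$, (7.5) gives
$$L^{\rm cl}_{3,n}\int_Ev^{p+1}\le\frac4\Lambda\int_E\bar w\nu\le\frac{8D_t}\Lambda.\tag{7.6}$$

Let $S=3\log\Lambda>1$. Define a continuous function $f$ by requiring that it vanish on $(-\infty,0]$, be linear on $[0,1]$, equal $e^{(s-S)/6}$ on $[1,S]$, and equal $1$ on $[S,\infty)$. Put $\chi=f(\log(h/h_0))$. This is a Lipschitz function vanishing outside $E$.

The eigenvalue equation and Jensen's trace inequality give
$$\operatorname{tr}(-\Delta\,\chi\varrho_t\chi)=\int\big((V-t)\chi^2+|\nabla\chi|^2\big)\nu-3\operatorname{tr}\chi^2(Z-t)_+^3,$$
$$\operatorname{tr}(\chi\varrho_t\chi/3)^{3/2}\le\operatorname{tr}\chi^2(Z-t)_+^3.$$
Apply Lemma 7 to $\chi\varrho_t\chi$, with $s=3$ and the potential $v\mathbf 1_E$. With (7.6) this yields
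$$\int\bar w\chi^2\nu\le\int\Big(h^2|\nabla\chi|^2-\tfrac16|\nabla(\chi h)|^2\Big)+\frac{8D_t}\Lambda.$$
We have
$$|\nabla(\chi h)|^2\ge\tfrac12\chi^2|\nabla h|^2-h^2|\nabla\chi|^2,\qquad h^2|\nabla\chi|^2\le2f'^2\big(|\nabla h|^2+\Lambda^6|\nabla h_0|^2\big).$$
So the integrand on the right is at most
$$\big(\tfrac73f'^2-\tfrac1{12}f^2\big)|\nabla h|^2+C\Lambda^6|\nabla h_0|^2.$$
The coefficient in parentheses is $O(1/\Lambda)$ on $[0,1]$ and nonpositive elsewhere. Also $I(\nu)\le6D_t$ by (7.5).

On $\{w>2^jt\}$ we have $h_0^2=\Lambda(1+1/d)^p\nu^0$, where $(1+1/d)^p\le2$. Elsewhere $h_0$ is constant. Therefore
$$\int\bar w\chi^2\nu\lesssim8^{-j}D_t+2^{21j}\int_{w>2^jt}|\nabla_y\sqrt{\nu^0}|^2.$$
In the region under consideration, $\nu>\bar\nu_t$ implies $\nu>\Lambda^6h_0^2$, and hence $\chi=1$. Also $w^3t^{-2}\le4^{j+1}\bar w$ there. Multiplying by $4^{j+1}$ and summing over $j$ proves (7.4).

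**Step 3: conclusion.** Split (7.3) according to whether $\nu_t\le\bar\nu_t$. By (7.1) and $\beta=51$,
$$\int_0^\infty t^{\beta-6}\bar\nu_t\,dt\lesssim w^{-2}\tilde\rho.$$
Since $w^{-2}\tilde\rho|\nabla_xV|^2=16|\nabla_x\sqrt{\tilde\rho}|^2$, the part $\nu_t\le\bar\nu_t$ is $\lesssim I_x$ by Lemma 9(b).

By Lemma 9(a), (7.4) and (7.2), the other part is
$$\lesssim R^{-2}\Big(D+\int_{\mathbb R^d}w^{\beta-3}|\nabla_y\sqrt{\nu^0}|^2\Big).$$
This is $\lesssim R^{-2}(D+I_y)$ by (7.1) and Lemma 9(b). ∎

## 8. Proof of Theorem 1

Since $Z_+\ge Z$, Lemma 9(c) gives
$$T_y+\mathcal S(Z_+)\ge\int\big(V\rho-L^{\rm cl}_{1,d}V^{1+d/2}\big)+D\ge\mathcal E+D-CR^2I_x.$$
Combine this with (5.1), with Proposition 8 for $A=Z_+$, and with Lemma 10:
$$T_x+T_y\ge\mathcal E+\frac\vartheta6I_y+(1-\vartheta)D-CR^2I_x-CR^{-2}(D+I_y).$$
Fix an absolute $R$ with $CR^{-2}\le\vartheta/12$. Since $D\ge0$, we obtain
$$T_x+T_y\ge\mathcal E+\frac\vartheta{12}I_y-C_3I_x,$$
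where $C_3$ is independent of $d$.

This holds for every choice of the $m$ coordinates called $x$. Averaging over all choices gives
$$\sum_j\int|\nabla u_j|^2\ge K_d^{\rm cl}\int\rho^{1+2/d}+\Big(\frac\vartheta{12}\Big(1-\frac md\Big)-C_3\frac md\Big)\int|\nabla\sqrt\rho|^2.$$
For all sufficiently large $d$, the coefficient is at least $c_0=\vartheta/24$. ∎

## References

[AL] M. Aizenman, E. H. Lieb, *On semi-classical bounds for eigenvalues of Schrödinger operators*, Phys. Lett. A 66 (1978).

[B] M. Baur, *On the blow-up of the one-particle Lieb–Thirring constant in dimension two*, arXiv:2611.21347.

[CR] T. Carvalho Corso, T. Ried, *On a variational problem related to the Cwikel–Lieb–Rozenblum and Lieb–Thirring inequalities*, Comm. Math. Phys. (2025).

[FHJN] R. L. Frank, D. Hundertmark, M. Jex, P. T. Nam, *The Lieb–Thirring inequality revisited*, J. Eur. Math. Soc. 23 (2021).

[FL1] R. L. Frank, S. Larson, *An asymptotic shape optimization problem for Riesz means of Laplacian eigenvalues*, arXiv:2604.18262.

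[FL2] R. L. Frank, S. Larson, *Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains*, Comm. Pure Appl. Math. 79 (2026).

[FLLS] R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, *A positive density analogue of the Lieb–Thirring inequality*, Duke Math. J. 162 (2013).

[HR] B. Helffer, D. Robert, *Riesz means of bounded states and semi-classical limit connected with a Lieb–Thirring conjecture II*, Ann. Inst. H. Poincaré Phys. Théor. 53 (1990).

[JMP] A. Jensen, É. Mourre, P. Perry, *Multiple commutator estimates and resolvent smoothness in quantum scattering theory*, Ann. Inst. H. Poincaré Phys. Théor. 41 (1984).

[LT] E. H. Lieb, W. Thirring, *Inequalities for the moments of the eigenvalues of the Schrödinger Hamiltonian and their relation to Sobolev inequalities*, in Studies in Mathematical Physics, Princeton, 1976.

[LW] A. Laptev, T. Weidl, *Sharp Lieb–Thirring inequalities in high dimensions*, Acta Math. 184 (2000).

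[N] P. T. Nam, *Lieb–Thirring inequality with semiclassical constant and gradient error term*, arXiv:1704.07188.

[OAI] OpenAI, *Sharp one-dimensional Lieb–Thirring constants*, preprint, September 2026.

[RS] L. Read, M. R. Schulz, *The sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues*, arXiv:2609.10478.

[SS] R. Seiringer, J. P. Solovej, *A simple approach to Lieb–Thirring type inequalities*, arXiv:2303.04504.

[St] J. Stubbe, *Universal monotonicity of eigenvalue moments and sharp Lieb–Thirring inequalities*, J. Eur. Math. Soc. 12 (2010).
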